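# Certifying Algorithms that Cache: Efficient Interactive Protocols Beyond Bounded Depth and Bounded Space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that every algorithm obtained by adding a cache to a side-effect-free recursive program of polynomial depth can be certified by a single prover, without cryptographic assumptions. Both the verifier's time and the prover's overhead are subpolynomial in the running time of the algorithm.

General protocols with an efficient prover are known for computations of small parallel depth and for computations of small space. A search that caches its results need not be of either kind. Consider a program of size $s$ whose calls are nested at most $h$ deep, and which takes $T$ steps when run with an unbounded cache. We give a protocol whose verifier runs in time $V=\mathrm{poly}(s)\cdot 2^{O(\sqrt{\log T\cdot\log h})}$ and whose prover runs in time $T^{1+\delta}V$, for any fixed $\delta>0$. The size of the cache does not appear. For constant $h$ this matches the best known bound for bounded space, due to Chen, Hong, Kalai and Xi. For general $h$ their protocol gives the exponent $\sqrt{\log T\cdot h}$.

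As a consequence, efficient certification extends from deterministic runs to nondeterministic state spaces. Safety and liveness of a system of size $s$ with $N$ reachable states can be certified with verifier time $\mathrm{poly}(s)\cdot N^{o(1)}$ and prover time $\mathrm{poly}(s)\cdot N^{3+o(1)}$. The verifier is polynomial in $s$ for $N$ up to $s^{O(\log s/\log\log s)}$.

## 1 Introduction

A conventional certificate for the verdict of a solver or model checker is often as large as the search that produced it. The theorem $\mathsf{IP}=\mathsf{PSPACE}$ [13, 19] offers an alternative: a verifier who may question the tool, and who accepts a small probability of error, needs only polynomial time. However, the prover in that theorem takes exponential time even on instances that the tool solves quickly.

Couillard, Czerner, Esparza and Majumdar [6] removed this obstacle for BDD-based QBF solving. They asked which other practical algorithms can be made *efficiently certifying*, that is, can act as an honest prover with polynomial overhead. Complexity theory gives two general answers. Goldwasser, Kalai and Rothblum [10] handle computations of small parallel depth. A line of work begun by Reingold, Rothblum and Rothblum [14, 3, 4] handles deterministic computations of small space. Its strongest result, by Chen, Hong, Kalai and Xi [4], certifies time $T$ and space $S$ with a $\mathrm{poly}(T)$ prover and a $\mathrm{poly}(S)\cdot2^{O(\sqrt{\log T})}$ verifier.

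Many reasoning algorithms fall outside both classes. They are sequential, because the result of one subproblem determines which subproblem is posed next. They also use memory comparable to their running time, because they store what they have already solved. Examples are QBF and game search with a table of solved positions, model counting with component caching, and explicit-state model checking. Removing the table restores small space, but can increase the running time exponentially.

In this paper we show that the verifier does not have to pay for the table. We consider *pure programs*: recursive programs with loops in which the result of a call depends only on its argument. Let such a program have size $s$ and nesting depth $h$, and let it take $T$ steps when every result is cached. Our main result (Theorem 1) certifies its output with verifier time
$$V=\mathrm{poly}(s)\cdot 2^{O(\sqrt{\log T\cdot\log h})}$$
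and prover time $T^{1+\delta}V$. For comparison, the uncached run can take $T^{\Theta(h)}$ steps, so applying [4] to it gives $2^{O(\sqrt{\log T\cdot h})}$. That bound is vacuous once $h\ge\log T$. Ours is $T^{o(1)}$ whenever $h=T^{o(1)}$.

The difference is decisive for reachability, where $h$ is about $\log T$. We obtain a protocol for explicit-state model checking whose prover is polynomial, and whose verifier is subpolynomial, in the number of *reachable* states (Theorem 2). To our knowledge, no protocol with both properties was known.

The proof has two parts. The first is a decomposition of cached runs. We show that a run with $R$ distinct calls contains a small set of *pivots* with the following property: if the pivots are evaluated rank by rank, all pivots of one rank in parallel, then each of them makes only $R/\lambda$ calls that are not yet cached. Finding the pivots requires running the program. But they are canonical, and a proposed set of pivots can be checked by a fast parallel computation once it has been evaluated.

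The second part turns this decomposition into a protocol. Here we use the recursion of [4], in which checksums alternate with a step that shrinks a batch of instances. Pivots take the place of the intermediate configurations of [4], and all instances of a batch share one cache, which the verifier never reads.

The results are theoretical, and they have two limits. The verifier is polynomial only when $\log T\cdot\log h=O(\log^2 s)$. Also, clause learning is not a pure computation, so the question of [6] remains open for CDCL solvers with a large clause database.

**Additional Related Work.** The approach of [6] has been extended to Davis–Putnam resolution [7] and to symbolic model checking [8]. For the algorithms they treat, such specialised protocols are far cheaper than ours. Arbitrary resolution proofs can be certified with two provers [9]. With computational soundness, collision-resistant hashing suffices for all computations [11], and one-way functions suffice for bounded space [15]. We use one prover and make no assumption about its power. For nondeterministic space $S$, the protocols of [10, 5] have a polynomial verifier, but their prover bound is $2^{O(S)}$, however few configurations are reachable.

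## 2 Preliminaries

**Interactive protocols.** In our protocols Verifier's coins are public. The honest Prover always convinces Verifier of a true statement, and no Prover convinces Verifier of a false one with probability above $1/2$. Repeating a protocol $t$ times reduces the error to $2^{-t}$. Running times refer to random-access machines, and logarithms are binary.

**Tables and polynomials.** Let $\mathbb F$ be a finite field of characteristic $2$. A *table* with $2^a$ rows of width $w$ is a map $X:\{0,1\}^a\to\{0,1\}^w$. Its multilinear extension is
$$\widetilde X(r)=\sum_{x\in\{0,1\}^a}\mathrm{eq}(r,x)\,X(x)\in\mathbb F^w,\qquad \mathrm{eq}(r,x)=\prod_{j=1}^a(1+r_j+x_j).$$
A *claim* is a pair $(r,v)\in\mathbb F^a\times\mathbb F^w$. It is *true for* $X$ if $\widetilde X(r)=v$. A list of claims is true if all its members are.

**Reductions.** Our protocols turn claims about the output of a computation into claims about its input.

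**Definition 1.** Let $g$ be a partial map between tuples of tables of fixed dimensions, with a designated set of *admissible* inputs. A *reduction for $g$ with error $\varepsilon$* is a protocol in which Verifier starts with a list of claims about the output tables and has no access to the input. Verifier either rejects or ends with one claim about each input table. For every admissible $X$ and every initial list:

1. (*Completeness*) If $g(X)$ is defined and the list is true for $g(X)$, then the honest Prover, who knows $X$, makes Verifier end with claims that are true for $X$.
2. (*Soundness*) Otherwise, for every Prover, Verifier ends with claims that are all true for $X$ with probability at most $\varepsilon$.

A *parallel algorithm of size $P$ and cost $\Delta$* is a PRAM program with concurrent reads and writes, using $P$ processors and $P$ memory cells. Its number of steps, word length, program length, and $\log P$ are all at most $\Delta$. It may report failure, in which case its output is undefined. The next lemma is a form of the protocol of [10]. Proofs of all numbered statements are in the appendices.

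**Lemma 1.** Let $g$ be computed by a parallel algorithm of size $P$ and cost $\Delta$. Then $g$ has a reduction, for lists of at most $\Delta$ claims and with all inputs admissible, with error $\mathrm{poly}(\Delta)/|\mathbb F|$. Verifier takes time $\mathrm{poly}(\Delta,\log|\mathbb F|)$, and Prover takes $P$ times as long. The point of each final claim is drawn uniformly by Verifier.

Applied to the identity map, the lemma *merges* several claims about a table into one.

Reductions compose. Suppose $g$ is computed by a sequence of steps that have reductions, and that each step receives an admissible input whenever all earlier steps are defined. Verifier runs the reductions from the last step to the first, keeps a list of pending claims, and merges claims about the same table. If some step is undefined, the reduction for the first such step produces a false claim. A false claim stays pending until the step that created its table replaces it by another false claim. So this is a reduction for $g$, and its error is at most the sum of the individual errors.

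## 3 Pure Programs

A *frame* is the local state of a procedure, including its program counter. Frames and values are strings of $n$ bits. Each frame contains a *level* in $\{0,\dots,h\}$.

**Definition 2.** A *pure program of depth $h$* is a boolean circuit $\Pi$ that assigns to each frame $q$ one of three instructions:

- **return** $v$, for a value $v$;
- **goto** $q'$, for a frame $q'$ of the same level;
- **call** $u$, for a frame $u$ of lower level. If the call returns $v$, execution resumes at a frame of the same level as $q$, which $\Pi$ computes from $(q,v)$.

An instruction that violates the conditions on levels returns $0^n$. The *size* of the program is $s=|\Pi|+h$. We write $\mathrm{val}(u)$ for the value returned by the execution that starts at $u$, if it terminates.

The *cached run* from a frame $u_0$ stores the value of every completed call and answers a repeated call in one step. Its *time* is the number of instructions it executes. Explicit levels are a mild requirement. If calls are never nested more than $h$ deep in the uncached run, adding a counter to the frames increases the cached time by a factor of at most $h+1$.

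**Example 1.** In a directed graph on bit strings, let $B_j(u)$ be the set of nodes at distance at most $2^j$ from $u$. Let $\mathrm{Next}(j,u,z)$ be the least element of $B_j(u)$ greater than $z$, or $\infty$ if there is none. For $j=0$ it is computed from the successors of $u$. For $j>0$ we use Savitch's recursion [18], but enumerate only midpoints that are reachable:

```
Next(j, u, z):
    best := ∞;  y := Next(j-1, u, -∞)
    while y ≠ ∞:
        best := min(best, Next(j-1, y, z))
        y := Next(j-1, u, y)
    return best
```

If $N$ nodes are reachable and $j=\lceil\log N\rceil$, the uncached run can take $N^{\Theta(\log N)}$ steps. The cached run takes $O(N^3\log N)$.

For the protocol it is convenient to eliminate loops.

**Definition 3.** A *recursion of fan-out $\phi$ and height $\eta$* operates on fixed-length strings, its *calls*, each with a rank $\mathrm{rk}(u)\in\{0,\dots,\eta\}$. It is given by a circuit that receives a call $u$ and the values of the first $j\le\phi$ children of $u$. The circuit outputs either $\mathrm{val}(u)$ or, if $j<\phi$, the next *child*, which has lower rank. The *size* of the recursion is the circuit size plus $\phi+\eta$. We write $\mathrm{Calls}(u)$ for the smallest set that contains $u$ and is closed under children.

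**Lemma 2.** Let $\Pi$ be a pure program of size $s$ and depth $h$, let $u_0$ be a frame, and let $T\ge 8$, $\ell=\lceil\log T\rceil$ and $b\ge1$ be integers. In time $\mathrm{poly}(s,\ell,2^b)$ one can construct a recursion of fan-out $2^b$ and height at most $(h+1)(\ell+1)/b$, together with a call $u^*$, such that:

(a) If $\mathrm{val}(u^*)=\mathsf{done}(v)$, then $\mathrm{val}(u_0)=v$.

(b) If the cached run from $u_0$ returns $v$ within $T$ steps, then $\mathrm{val}(u^*)=\mathsf{done}(v)$ and $|\mathrm{Calls}(u^*)|\le(\ell+1)T$.

**Structure of the rest of the paper.** Section 4 presents CacheCertify, an interactive protocol for evaluating recursions. Section 5 bounds its cost and derives Theorem 1. Section 6 applies the theorem to model checking and to solvers.

## 4 An Interactive Protocol for Recursions

Fix a recursion of size $s$, height $\eta$ and fan-out $\phi$, where $\phi$ is a power of two. Prover wants to establish the value of a call $u^*$, and announces a bound $R\ge2$ on $|\mathrm{Calls}(u^*)|$. The protocol has a parameter $\lambda\ge 2$, also a power of two. We set
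$$m=\Big\lceil\frac{\log R}{\log\lambda}\Big\rceil,\qquad \Lambda=\phi\lambda,\qquad M=2\cdot4^m\binom{\eta+m}{m},\qquad D=s+\Lambda+M.$$
Verifier will run in time $\mathrm{poly}(D)$.

We also fix $\varepsilon=1/(8M)$, $d=\lceil\Lambda\ln(4/\varepsilon)\rceil$, and the least power of two $k_0\ge8d^2/\varepsilon$. Let $w=\mathrm{poly}(D)$ be a row width that can hold $\Lambda(\eta+1)$ calls or blanks and satisfies $2^w\ge 8dm\log\Lambda/\varepsilon$. Finally, $\log|\mathbb F|$ is a sufficiently large polynomial in $D$.

### 4.1 Pivots

A *cache* is a set $Z$ of calls that is closed under children, stored together with the correct values. Given $Z$, evaluating $u$ requires the calls
$$\mathrm{New}_Z(u)=\mathrm{Calls}(u)\setminus Z.$$

Suppose $|\mathrm{New}_Z(u)|\le\lambda N$ for an integer $N\ge1$. We want to divide the evaluation of $u$ into few jobs of size at most $N$. Cutting the run into consecutive segments does not suffice, because each segment reads the cache entries of the earlier ones. There would be $\lambda$ sequential stages, and nothing would be gained. We need a number of stages that is independent of $\lambda$.

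We build a set $Q$ of *pivots*. For the current $Q$, let
$$\mathrm{Rest}_t(x)=\mathrm{New}_Z(x)\setminus\bigcup_{p\in Q,\ \mathrm{rk}(p)\le t}\mathrm{Calls}(p).$$
A call $x$ is *heavy* if $\phi\cdot|\mathrm{Rest}_{\mathrm{rk}(x)}(x)|\ge N$.

```
Pivots(Z, u, N):
    Q := ∅
    while u is heavy:
        x := u
        while x has a heavy child:
            x := the first heavy child of x
        add x to Q
    return Q ∪ {u}
```

The descent is the one used to find a separator in a tree [20]. What matters for shared subcomputations is which pivots count towards heaviness. Counting pivots of equal rank keeps their number small. Ignoring pivots of higher rank allows evaluation in order of rank.

**Lemma 3.** Let $|\mathrm{New}_Z(u)|\le\lambda N$. Then $\mathrm{Pivots}(Z,u,N)$ returns a set $Q\subseteq\mathrm{Calls}(u)$ containing $u$ such that:

(a) $Q$ contains at most $\Lambda$ calls of each rank.

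(b) Every $p\in Q$ satisfies $|\mathrm{Rest}_{\mathrm{rk}(p)-1}(p)|\le N$.

**Example 2.** Let $F_t$ have rank $t$ and, for $t\ge2$, children $F_{t-1}$ and $F_{t-2}$. For $Z=\emptyset$, $u=F_{11}$, $\phi=2$ and $N=6$, the pivots are $F_2,F_5,F_8,F_{11}$. Each needs three new calls once the pivots of lower rank have been evaluated.

### 4.2 Batches

We apply Lemma 3 recursively at *scales* $i=m,\dots,1$, with $N=\lambda^{i-1}$. The jobs soon become too numerous for Verifier to read, so we treat them in batches.

A *batch of rank $\rho$ and length $k$* is a pair of tables $(Z,U)$. The table $Z$ is a cache with at most $\lambda^m$ entries, sorted and padded with blanks to $\lambda^m$ rows. The table $U$ has $k$ rows $U_j$, each of them blank or a call of rank at most $\rho$. Blanks are encoded by zeros, and their set of calls is empty. At scale $i$ we only use lengths $k\le\Lambda^{m-i}$ that are powers of $\Lambda$.

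**Definition 4.** The *hint table* $H_i(Z,U)$ has $k$ rows of width $w$. If $i\ge1$ and $U_j$ is a call with $|\mathrm{New}_Z(U_j)|\le\lambda^i$, then row $j$ lists $\mathrm{Pivots}(Z,U_j,\lambda^{i-1})$ in sorted order, using $\Lambda$ slots for each rank. Otherwise row $j$ is zero. With $Z^+=Z\cup\bigcup_j\mathrm{Calls}(U_j)$, we set
$$g_i(Z,U)=\big(Z^+,\,H_i(Z,U)\big).$$
This is defined if and only if $|Z^+|\le\lambda^m$ and $|\mathrm{New}_Z(U_j)|\le\lambda^i$ for all $j$.

The hint table is defined for every batch, even when $g_i$ is not. Its row $j$ depends only on $Z$ and $U_j$.

For $i\ge1$, the following procedure $\mathrm{Check}_i(Z,U,Y)$ computes $g_i$ with the help of an untrusted table $Y$ of the same dimensions as the hint table.

1. Fail unless every slot of $Y$ for a rank $t\le\rho$ is blank or holds a call of rank $t$.
2. Set $Z_0=Z$. For $t=0,\dots,\rho$, collect the $k\Lambda$ slots of $Y$ for rank $t$ in a table $U^{(t)}$. Let $Z_{t+1}$ be the first component of $g_{i-1}(Z_t,U^{(t)})$, and fail if this is undefined.
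3. Fail unless every call $U_j$ belongs to $Z_{\rho+1}$ and satisfies $|\mathrm{New}_Z(U_j)|\le\lambda^i$. Use $Z_{\rho+1}$ to compute $H_i(Z,U)$, and fail unless it equals $Y$. Return $(Z_{\rho+1},Y)$.

**Lemma 4.** Let $(Z,U)$ be a batch of rank $\rho$ and length $k$, and let $Y$ be arbitrary.

(a) Every input of $g_{i-1}$ reached in step 2 is a batch of rank $t$ and length $k\Lambda$.

(b) $\mathrm{Check}_i(Z,U,Y)$ is defined if and only if $g_i(Z,U)$ is defined and $Y=H_i(Z,U)$. In that case the two are equal.

(c) The map $g_0$, and all steps of $\mathrm{Check}_i$ other than the applications of $g_{i-1}$, have parallel algorithms of size $\Lambda^m\,\mathrm{poly}(D)$ and cost $\mathrm{poly}(D)$.

### 4.3 Thinning

Two tables are *close* if they differ in at most $d$ rows. A list of claims is *far from* $Y$ if it is false for every table close to $Y$. For a list $J$ of row indices, $Y_J$ denotes the table formed by those rows.

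A far list can be turned into a false claim about a small fraction of the rows. This is an interactive proof of proximity [17, 16], in the row-wise form of [3, 4]. Appendix E gives a direct proof for our parameters, based on the folding method of [16].

**Lemma 5.** Let $k$ be a power of $\Lambda$ with $k_0<k\le\Lambda^m$. There is a protocol Thin in which Verifier starts with two claims about a table $Y$ with $k$ rows of width $w$. Verifier either rejects, or ends with a list $J$ of $k/\Lambda$ indices and a claim about $Y_J$.

(a) If the initial claims are true and Prover is honest, the final claim is true.

(b) If the initial claims are far from $Y$, Verifier ends with a true claim with probability at most $\varepsilon$.

(c) Verifier takes time $\mathrm{poly}(D)$, and Prover takes time $k\cdot\mathrm{poly}(D)$. The list $J$ is implicit: each entry is computable from Verifier's coins in time $\mathrm{poly}(D)$.

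### 4.4 CacheCertify: An Interactive Protocol for Recursions

We first define a reduction $\mathrm{Reduce}(i,\rho,k)$ for $g_i$. Its admissible inputs are the batches of rank $\rho$ and length $k$. For $i=0$ it is given by Lemmas 1 and 4(c).

Let $i\ge1$. Composing Lemma 1 with $\mathrm{Reduce}(i-1,t,k\Lambda)$ for $t=\rho,\dots,0$ gives a reduction for $\mathrm{Check}_i$. Verifier regards its claims about $g_i(Z,U)$ as claims about $\mathrm{Check}_i(Z,U,Y)$. The honest Prover takes $Y=H_i(Z,U)$.

**Short batches ($k\le k_0$).** Prover sends $Y$. The parties run the reduction for $\mathrm{Check}_i$. Verifier tests the resulting claim about $Y$ directly, and ends with the claims about $Z$ and $U$.

**Long batches ($k>k_0$).**

(a) Verifier draws a uniform point $r_0$, and Prover makes a claim $(r_0,v_0)$ about $Y$.

(b) The parties run the reduction for $\mathrm{Check}_i$. It yields claims about $Z$, $U$ and $Y$.

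(c) They run Thin on the two claims about $Y$. It yields a list $J$ and a claim about $Y_J$.

(d) They regard this as a claim about $H_i(Z,U_J)$ and run $\mathrm{Reduce}(i,\rho,k/\Lambda)$. It yields claims about $Z$ and $U_J$.

(e) By Lemma 1, they turn the claim about $U_J$ into one about $U$. They then merge the claims about $Z$ and $U$ with those from (b).

**The full protocol.** Prover announces a value $v$. The parties apply Lemma 1 to the algorithm that fails unless its input contains the entry $(u^*,v)$. They regard the resulting claim as one about the first component of $g_m(\emptyset,u^*)$, and run $\mathrm{Reduce}(m,\eta,1)$. The final claims concern the empty cache and the single row $u^*$. Verifier accepts if they are true.

**Proposition 1 (CacheCertify is complete and sound).** If $\mathrm{val}(u^*)=v$ and $|\mathrm{Calls}(u^*)|\le R$, the honest Prover always makes Verifier accept. If $\mathrm{val}(u^*)\ne v$, then Verifier accepts with probability at most $1/2$, for every Prover.

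The argument for long batches follows [4]. At most one table close to the true hints agrees with the answer in (a). By Lemma 4(b), this table cannot justify a false claim, so step (b) excludes it or yields a false claim about the batch. If it is excluded, the claims are far from the true hints, and Thin passes a false claim to a shorter batch.

## 5 A Cache-based Prover

Prover first evaluates $u^*$ and keeps the cache. In an honest execution, every pivot at every scale belongs to $\mathrm{Calls}(u^*)$. So Prover never evaluates a call that the original computation did not make, and obtains all its tables by searching the stored cache.

Pivots of equal rank may share work, which the batch then repeats. The bound on the total work grows only by a factor $\phi$ per scale, because one job of size $\lambda^i$ is replaced, in each stage, by $\phi\lambda$ jobs of size $\lambda^{i-1}$.

**Proposition 2.** CacheCertify invokes Reduce at most $M$ times. Verifier runs in time $\mathrm{poly}(D)$, and the honest Prover runs in time $R\cdot\phi^m\cdot\mathrm{poly}(D)$.

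### 5.1 Efficient Certification

It remains to balance $\lambda$ against $M$ and to apply Lemma 2.

**Theorem 1 (Main Result).** There is a public-coin interactive protocol whose input is a pure program of size $s$ and depth $h\ge2$, a frame $u_0$, a value $v$, an integer $T\ge8$, and a number $\delta\in\{1,\frac12,\dots,\frac1{\lceil\log T\rceil}\}$. For some
$$V=s^{O(1)}\cdot2^{O\left(\sqrt{\log T\cdot\log(h/\delta)}\right)},$$
with absolute constants, it has the following properties.

(a) If the cached run from $u_0$ returns $v$ within $T$ steps, the honest Prover always makes Verifier accept, and runs in time $T^{1+\delta}\,V$.

(b) If $\mathrm{val}(u_0)$ is undefined or differs from $v$, then Verifier accepts with probability at most $1/2$, for every Prover.

(c) Verifier runs in time $V$.

Soundness does not depend on $T$ being a correct bound, so Prover may announce $T$ after solving the instance.

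Constant $\delta$ gives the bound in the introduction. For $\delta=1/\lceil\log T\rceil$, Prover runs in time $O(TV)$, where $V=s^{O(1)}2^{O(\sqrt{\log T\cdot\log(h\log T)})}$. Recall that $h\le s$. Hence, for every fixed $\gamma>0$, *every* pure program can be certified with Verifier time $T^{\gamma}\,\mathrm{poly}(s)$ and Prover time $T^{1+\gamma}\,\mathrm{poly}(s)$.

### 5.2 The dependence on depth

Theorem 1 gives Verifier time $|\Pi|^{O(1)}\,T^{o(1)}$ whenever $h=T^{o(1)}$. The same bound for all $h\le T^\gamma$, for any fixed $\gamma>0$, would imply $\mathsf{TIME}(2^{O(n)})\subseteq\mathsf{SPACE}(2^{o(n)})$.

Indeed, a cell of a Turing machine tableau is a function of three cells in the previous row. A machine running in time $2^{O(n)}$ therefore gives a pure program with $|\Pi|=\mathrm{poly}(n)$ and $h,T\le2^{O(n)}$. We may increase the bound $T$ polynomially until $h\le T^\gamma$. Finally, the optimal acceptance probability of a protocol can be computed in space polynomial in Verifier's time.

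## 6 Applications

**Explicit-state model checking.** A *system of size $s$* consists of an initial state and a circuit of size $s$. Given a state, the circuit lists its successors and says whether the state is *marked*. The number of reachable states is often tiny compared with the number of bit strings that encode states.

**Theorem 2.** Given a system of size $s$ and a bound $N\ge4$ on its number of reachable states, Prover can certify the number of reachable states, whether a marked state is reachable, and whether a marked state lies on a reachable cycle. Verifier runs in time
$$\mathrm{poly}(s)\cdot2^{O(\sqrt{\log N\cdot\log\log N})},$$
and Prover runs in time $\mathrm{poly}(s)\cdot N^{3+o(1)}$. Soundness holds even if the bound $N$ is wrong.

The second question is safety verification. The third, applied to the product with a Büchi automaton, is LTL model checking [21]. Taking the states to be machine configurations gives a nondeterministic counterpart of the theorem of [4], at the price of a factor $\log\log n$ in the exponent.

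**Corollary 1.** Let $L$ be accepted by a nondeterministic polynomial-space machine with $n^{O(\log n/\log\log n)}$ reachable configurations on inputs of length $n$. Then $L$ and its complement have interactive protocols in which Verifier is polynomial in $n$, and Prover is polynomial in $n$ and the number of reachable configurations.

**Solvers with a cache.** Consider a search procedure for SAT, #SAT or QBF that branches on a variable, simplifies, splits the result into components, and caches their values, as in [2]. It may skip or reorder subproblems according to the values of earlier ones. Assume that its heuristics are deterministic, run in polynomial time, and depend only on the current residual formula and the values returned to it.

Such a procedure is a pure program, in which the level of a call is its number of variables. For a formula of size $s$ solved in $T$ steps we have $\log T\le\mathrm{poly}(s)$. So Theorem 1 bounds both Verifier's time and Prover's multiplicative overhead by $\mathrm{poly}(s)\cdot2^{O(\sqrt{\log T\cdot\log s})}$.

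## 7 Conclusion

An algorithm can be both sequential and memory-intensive and still admit an efficient prover and a subpolynomial verifier. It suffices that its memory is a cache for a pure recursion of moderate depth. This covers search with formula caching and, with polynomial overhead, the exploration of nondeterministic state spaces.

Three questions remain. Can the cubic prover of Theorem 2 be made almost linear? Can the verifier be made polynomial for all $T$? This is open already for programs without calls. And can the method handle a store of learned clauses, whose contents depend on the history of the search?

## A Proof of Lemma 1

We use the standard deterministic simulation of a PRAM on a hypercube with $2^a=O(P)$ nodes [12, Chapter 3]. To simulate a step, one sorts the memory requests together with the memory cells using the bitonic network, serves them by a prefix computation, and sorts them back. This takes $\mathrm{poly}(a)$ rounds. In each round, all nodes exchange data along one dimension and apply the same circuit to their data and their index.

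Call a map $C:\{0,1\}^a\to\{0,1\}$ a *column*. The simulation is a straight-line program on columns, of length $\mathrm{poly}(\Delta)$, with instructions
$$C(x):=1,\qquad C(x):=x_j,\qquad C(x):=C'(x\oplus t),\qquad C(x):=1+C'(x)\,C''(x).$$
Input and output tables with fewer than $2^a$ rows are represented by columns that ignore the extra coordinates. Their multilinear extensions ignore these coordinates too. One output bit indicates success, and Verifier adds the claim that it equals $1$.

Verifier processes the columns in reverse order. Let $(r_j,v_j)$ be the pending claims about $C$. Verifier draws $\gamma\in\mathbb F$ and runs the sumcheck protocol [13] on
$$\sum_j\gamma^jv_j=\sum_{x\in\{0,1\}^a}\Big(\sum_j\gamma^j\,\mathrm{eq}(r_j,x)\Big)\widetilde C(x).$$
This leaves one claim $(r,v)$ about $C$, at a uniform point. For the first two kinds of instruction, Verifier tests it directly. For the third, it becomes the claim $(r+t,v)$ about $C'$, since $\mathrm{eq}(r,x\oplus t)=\mathrm{eq}(r+t,x)$. For the fourth, a sumcheck on
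$$v=\sum_x\mathrm{eq}(r,x)\big(1+\widetilde{C'}(x)\,\widetilde{C''}(x)\big)$$
leaves one claim about each of $C'$ and $C''$.

The columns of an input table are merged in parallel, using the same coins, so that they end with a common uniform point. For an input column without claims, Prover simply states its value at that point.

There are $\mathrm{poly}(\Delta)$ random choices in total. Each of them eliminates a false claim only if it is a root of a fixed nonzero polynomial of degree at most $\mathrm{poly}(\Delta)$. This gives the error bound. Prover performs each sumcheck with $2^a\,\mathrm{poly}(\Delta)$ field operations, by storing the values of each multilinear factor and halving these arrays after each challenge. ∎

## B Proof of Lemma 2

We begin with $b=1$. The calls are pairs $(q,e)$, where $q$ is a frame and $0\le e\le\ell$. The rank of $(q,e)$ is $\mathrm{level}(q)\cdot(\ell+1)+e$. The call advances the execution from $q$ by $2^e$ instructions of the current procedure. Its value is $\mathsf{at}(q')$, $\mathsf{done}(v)$ or $\mathsf{timeout}$.

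- The call $(q,0)$ executes the instruction of $q$. For **return** $v$ its value is $\mathsf{done}(v)$, and for **goto** $q'$ it is $\mathsf{at}(q')$. For **call** $u$ it has the child $(u,\ell)$. If the child has value $\mathsf{done}(v)$, the result is $\mathsf{at}(q')$, where $q'$ is the frame at which execution resumes (or $\mathsf{done}(0^n)$ if $q'$ has the wrong level). Otherwise the result is $\mathsf{timeout}$.
- For $e>0$, the first child of $(q,e)$ is $(q,e-1)$. If its value is $\mathsf{at}(q')$, there is a second child $(q',e-1)$. The value of $(q,e)$ is the value of its last child.

Children have lower rank, and all ranks are below $(h+1)(\ell+1)$. Malformed calls return $\mathsf{timeout}$ at once. Let $u^*=(u_0,\ell)$. By induction on rank, every value other than $\mathsf{timeout}$ describes the execution correctly. This proves (a).

Under the hypothesis of (b), every procedure call in the run returns within $T\le2^\ell$ of its own instructions, so no timeout occurs. For each $(q,e)\in\mathrm{Calls}(u^*)$, the cached run executes an instruction at the frame $q$. There are at most $T$ such frames, which proves (b).

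For general $b$, replace each rank $t$ by $\lfloor t/b\rfloor$, and let each call evaluate internally all its descendants of the same new rank. When unfolded, these descendants form a binary tree with at most $b$ levels. The tree has fewer than $2^b$ nodes, and at most $2^b$ edges leave it. These edges lead to the new children. Values are unchanged, and $\mathrm{Calls}(u^*)$ can only shrink. ∎

## C Proof of Lemma 3

All pivots are reached from $u$ by following children, so $Q\subseteq\mathrm{Calls}(u)$.

**Part (a).** When the loop adds a call $x$ of rank $t$, let $A_x$ be the set $\mathrm{Rest}_t(x)$ just before the addition. Then
$$A_x\subseteq\mathrm{New}_Z(u)\cap\mathrm{Calls}(x)\qquad\text{and}\qquad|A_x|\ge N/\phi.$$
Moreover, $A_x$ is disjoint from $\mathrm{Calls}(p)$, and hence from $A_p$, for every earlier pivot $p$ of rank $t$. So the loop adds a call of rank $t$ at most $\lambda N/(N/\phi)=\Lambda$ times. In particular, it terminates. The call $u$ is the only element of $\mathrm{Calls}(u)$ of its rank, so adding it at the end preserves the bound.

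**Part (b).** The sets $\mathrm{Rest}_t(x)$ shrink as $Q$ grows. So it suffices to prove the bound at the moment when $p$ is added. Let $t=\mathrm{rk}(p)$.

Suppose the loop adds $p$. No child $y$ of $p$ is heavy, so $\phi\,|\mathrm{Rest}_{\mathrm{rk}(y)}(y)|\le N-1$. Since $\mathrm{rk}(y)\le t-1$, we have
$$\mathrm{Rest}_{t-1}(p)\subseteq\{p\}\cup\bigcup_{y\text{ child of }p}\mathrm{Rest}_{\mathrm{rk}(y)}(y).$$
There are at most $\phi$ children, so this set has at most $N$ elements.

Otherwise $p=u$ is added in the last line. Then $Q$ contains no call of rank $t$ beforehand, and so $\mathrm{Rest}_{t-1}(u)=\mathrm{Rest}_t(u)$. This set has fewer than $N/\phi$ elements, because $u$ is not heavy. ∎

## D Proof of Lemma 4

**Part (a).** Step 1 guarantees the format of $U^{(t)}$. Whenever $g_{i-1}$ is defined on a batch, its first component is a cache with at most $\lambda^m$ entries. The statement follows by induction on $t$. Wrong hints may add irrelevant calls to the cache, but they never add wrong values.

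**Part (b).** Suppose $\mathrm{Check}_i$ is defined. By step 3, all sets $\mathrm{New}_Z(U_j)$ have size at most $\lambda^i$, and $Y=H_i(Z,U)$. The pivots in row $j$ lie in $\mathrm{Calls}(U_j)$ and include $U_j$. Hence $Z_{\rho+1}=Z^+$, and this cache has at most $\lambda^m$ entries. So $g_i(Z,U)$ is defined and equals the output.

Conversely, suppose $g_i(Z,U)$ is defined and $Y=H_i(Z,U)$. We show by induction on $t$ that $Z_t$ is defined and consists of $Z$ together with $\mathrm{Calls}(p)$ for all pivots $p$ of rank below $t$, from all rows. Let $p$ be a pivot of rank $t$ in row $j$. Then $\mathrm{New}_{Z_t}(p)\subseteq\mathrm{Rest}_{t-1}(p)$, where $\mathrm{Rest}$ refers to the pivots of row $j$. By Lemma 3(b), this set has at most $\lambda^{i-1}$ elements. The extended cache is contained in $Z^+$, so it is not too large. Hence $Z_{t+1}$ is defined and has the stated form. Finally $Z_{\rho+1}=Z^+$, and step 3 succeeds.

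**Part (c).** A processor can look up a call in a cache by binary search. If a call is in a cache, its children can be computed by at most $\phi$ successive lookups.

For $g_0$, note that $|\mathrm{New}_Z(u)|\le1$ holds exactly when all children of $u$ are in $Z$. One processor per row tests this and computes the value. The new entries are then sorted into $Z$, duplicates are removed, and the size is tested.

In $\mathrm{Check}_i$, only step 3 needs an argument. Assume that all calls $U_j$ have been found in $Z_{\rho+1}$. Since $Z$ is closed under children, $\mathrm{New}_Z(U_j)$ consists of the calls reachable from $U_j$ along paths that avoid $Z$. We compute it by $\eta+1$ rounds of parallel breadth-first search. After each round we remove duplicates, and fail if more than $\lambda^i$ calls have been found.

A test for heaviness takes two more searches inside $\mathrm{New}_Z(U_j)$: one from the call in question, and one from the relevant pivots. By Lemma 3(a), the outer loop of Pivots runs at most $\Lambda(\eta+1)$ times. Each iteration makes $O(\phi(\eta+1))$ tests. So the cost is $\mathrm{poly}(D)$.

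All rows are processed simultaneously. The size is $(\lambda^m+k\lambda^i)\,\mathrm{poly}(D)$, and $k\lambda^i\le\Lambda^m$. ∎

## E Proof of Lemma 5

**Generic points.** Call $r\in\mathbb F^a$ *generic* if $\sum_{x\in S}\mathrm{eq}(r,x)\ne0$ for every nonempty $S\subseteq\{0,1\}^a$ with $|S|\le3d$. Each of these sums is a nonzero multilinear polynomial in $r$. By the Schwartz–Zippel lemma, for $2^a\le k$ a uniform point fails to be generic with probability at most $(k+1)^{3d}\log k/|\mathbb F|$. Considering one column at a time gives:

> (G) If $r$ is generic, a table $E$ has at most $3d$ nonzero rows, and $\widetilde E(r)=0$, then $E=0$.

Deleting the first coordinate of a generic point leaves a generic point. To see this, take $S$ inside the half $x_1=0$.

**Close tables.** At most $(k2^{2w})^d$ tables are close to a given table with at most $k$ rows of width at most $2w$. By a union bound, an application of Lemma 1 is sound for all of them simultaneously, except with probability $(k2^{2w})^d\,\mathrm{poly}(D)/|\mathbb F|$.

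We take $\log|\mathbb F|=\mathrm{poly}(D)$ so large that these failures and all non-generic points have total probability at most $\varepsilon/4$. We disregard them below.

**The protocol.** Identify rows with elements of the field $\mathbb G=\mathrm{GF}(2^w)$. Multiplication by $c\in\mathbb G$ is given by a binary $w\times w$ matrix, which also acts on $\mathbb F^w$. With this action, the map $X\mapsto\widetilde X(r)$ is $\mathbb G$-linear.

The parties set $W=Y$ and merge the initial claims into one claim $(r,v)$. While $W$ has more than $k_0$ rows, they *fold* it as follows.

1. Let $W_0,W_1$ be the halves of $W$, and write $r=(r_1,r')$. Prover makes claims $(r',v_0)$ and $(r',v_1)$ about the halves. Verifier checks that $v=(1+r_1)v_0+r_1v_1$.
2. Verifier draws a uniform row index $t$ of a half. Let $W^t(x)=(W_0(x),\,W_1(x\oplus t))$. Lemma 1, applied to the map $W^t\mapsto(W_0,W_1)$, yields a claim $(r^*,(y_0,y_1))$ about $W^t$.
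3. Verifier draws $c\in\mathbb G$ uniformly. The new table is $x\mapsto W_0(x)+c\,W_1(x\oplus t)$, and the new claim is $(r^*,\,y_0+cy_1)$.

When $k_0$ rows remain, Prover sends a table $W'$, and Verifier checks that the current claim is true for $W'$. Verifier then samples $k_0/\Lambda$ row indices independently and uniformly.

Each row of $W$ is a linear combination of $k/k_0$ rows of $Y$. The indices and coefficients are computable from the choices of $t$ and $c$. Let $J$ list the $k/\Lambda$ indices belonging to the sampled rows. The parties apply Lemma 1 to the algorithm that reads $Y_J$, computes the sampled rows of $W$, and fails unless they agree with $W'$. This gives the final claim.

Parts (a) and (c) follow from this description. For part (b), we show that the current claim remains far from $W$. This holds after the initial merge.

**Step 2 preserves farness.** By (G), for each $j\in\{0,1\}$ there is at most one table $E_j$ with at most $d$ nonzero rows such that $(r',v_j)$ is true for $W_j+E_j$. These tables are determined before $t$ is drawn.

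Suppose some table close to $W^t$ is mapped to a pair for which both claims are true. Then $E_0$ and $E_1$ exist, and the pair is $(W_0+E_0,\,W_1+E_1)$. The table with these halves satisfies $(r,v)$, so $E_0$ and $E_1$ together have more than $d$ nonzero rows. Closeness to $W^t$ then requires $t=x\oplus x'$ for some $x,x'$ with $E_0(x)\ne0$ and $E_1(x')\ne0$.

If the halves have $k'$ rows, this has probability at most $d^2/k'$. Otherwise the new claim is far from $W^t$. Summed over all folds, the failure probability is at most $2d^2/k_0\le\varepsilon/4$.

**Step 3 preserves farness.** We use a standard argument about lines close to a linear code, as in [17, 1]. Write
$$(z_0,z_1)=(y_0,y_1)+\widetilde{W^t}(r^*).$$
Call $c$ *bad* if some table $E^c$ with at most $d$ nonzero rows satisfies $\widetilde{E^c}(r^*)=z_0+cz_1$. If $c$ is not bad, the new claim is far from the new table. We show that at most $2d$ values are bad.

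Assume there are more. Take distinct bad values $c,c'$, and set
$$A_1=(c+c')^{-1}(E^c+E^{c'}),\qquad A_0=E^c+cA_1.$$
Then $\widetilde{A_0}(r^*)=z_0$ and $\widetilde{A_1}(r^*)=z_1$. The set $S$ of rows where $(A_0,A_1)$ is nonzero has size at most $2d$.

For every bad $c''$, the table $A_0+c''A_1+E^{c''}$ has at most $3d$ nonzero rows, and its extension vanishes at $r^*$. By (G), $A_0+c''A_1=E^{c''}$. For each $x\in S$, at most one $c''$ satisfies $A_0(x)+c''A_1(x)=0$. So for some bad $c''$ the table $E^{c''}$ is nonzero on all of $S$, which gives $|S|\le d$.

But then $W^t+(A_0,A_1)$ is close to $W^t$ and satisfies the claim from step 2, a contradiction. Summed over all folds, the probability of drawing a bad $c$ is at most $2d\log k/2^w\le\varepsilon/4$.

**Sampling.** If the last claim is far from $W$ and true for $W'$, then these tables differ in more than $d$ rows. The sample misses all such rows with probability at most
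$$(1-d/k_0)^{k_0/\Lambda}\le e^{-d/\Lambda}\le\varepsilon/4.$$
If it hits one, the last algorithm fails on $Y_J$, so Verifier rejects or ends with a false claim. The four error terms sum to at most $\varepsilon$. ∎

## F Proof of Proposition 1

Let $\nu(i,\rho,k)$ be the number of invocations of Reduce in a complete execution of $\mathrm{Reduce}(i,\rho,k)$, including the outermost one. We prove that $\mathrm{Reduce}(i,\rho,k)$ is a reduction for $g_i$ with error at most $2\varepsilon\,\nu(i,\rho,k)$. The induction is on $i$ and, for fixed $i$, on $k$.

Apart from Thin and the nested invocations, an invocation applies Lemma 1 at most $\mathrm{poly}(D)$ times and draws at most one point $r_0$. We take $\mathbb F$ so large that the errors of these applications, plus the probability that $r_0$ is not generic, sum to at most $\varepsilon$. This also settles the case $i=0$.

Let $i\ge1$. Fix a batch $(Z,U)$ and write $H=H_i(Z,U)$. By Lemma 4(a), the induction hypothesis and composition, the reduction for $\mathrm{Check}_i$ is complete and sound on $(Z,U,Y)$ for every fixed $Y$.

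**Completeness.** Suppose $g_i(Z,U)$ is defined and the initial claims are true. By Lemma 4(b), they are true for $\mathrm{Check}_i(Z,U,H)$. For every $J$, the value $g_i(Z,U_J)$ is defined as well, and its hint table is $H_J$. So every subprotocol starts and ends with true claims.

**Soundness.** Suppose $g_i(Z,U)$ is undefined or an initial claim is false. By Lemma 4(b):

> ($*$) For every $Y$, either $\mathrm{Check}_i(Z,U,Y)$ is undefined or an initial claim is false for it.

In what follows, each conclusion holds except with the error of the subprotocol involved, and we assume that Verifier has not rejected.

For a short batch, apply ($*$) to the table $Y$ sent by Prover. The reduction for $\mathrm{Check}_i$ yields a false claim about $Z$, $U$ or $Y$. Verifier tests the claim about $Y$, so one of the other two is false.

For a long batch, (G) shows that at most one table $Y^*$ close to $H$ satisfies the claim from step (a). If there is none, that claim is already far from $H$. Otherwise $Y^*$ is determined before step (b) begins, and we apply ($*$) to it. Step (b) then yields a claim that is false for $Z$, $U$ or $Y^*$. So after step (b), one of the following holds.

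1. A claim about $Z$ or $U$ is false.
2. The two claims about $Y$ are far from $H$.

In the first case, merging in step (e) preserves a false claim. In the second case, Lemma 5 yields a claim that is false for $H_J=H_i(Z,U_J)$. Thus $g_i(Z,U_J)$ is undefined or violates this claim. By the induction hypothesis, step (d) yields a false claim about $Z$ or $U_J$. Step (e) turns it into a false claim about $Z$ or $U$.

The total error is at most $\varepsilon$ for Thin, plus $\varepsilon$ for the other local steps, plus the errors of the nested invocations. This completes the induction.

**The full protocol.** If $|\mathrm{Calls}(u^*)|\le R\le\lambda^m$, then $g_m(\emptyset,u^*)$ is defined and its cache contains $(u^*,\mathrm{val}(u^*))$. This gives completeness.

If $v\ne\mathrm{val}(u^*)$, then either $g_m(\emptyset,u^*)$ is undefined or its cache does not contain $(u^*,v)$. The count in Appendix G gives $\nu(m,\eta,1)\le M$. So Verifier accepts with probability at most $2\varepsilon M+\varepsilon<1/2$. ∎

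## G Proof of Proposition 2

**Number of invocations.** An invocation with parameters $(i,\rho,k)$ has two kinds of children. A *descent* leads to $(i-1,t,k\Lambda)$, once for each $t\le\rho$. A *thinning* leads to $(i,\rho,k/\Lambda)$, at most once.

A path from $(m,\eta,1)$ contains at most $m$ descents. It contains no more thinnings than descents, because lengths are at least $1$. So there are fewer than $2^{2m+1}$ possible patterns of descents and thinnings.

The ranks chosen at the descents form a non-increasing sequence in $\{0,\dots,\eta\}$. For each pattern there are at most $\binom{\eta+m}{m}$ such sequences. The pattern and the sequence determine the invocation, so there are at most $M$ invocations. The same description shows that $k\le\Lambda^{m-i}$ throughout.

**Verifier.** By Lemmas 1, 4(c) and 5(c), Verifier spends time $\mathrm{poly}(D)$ in each invocation, not counting nested ones. The bound follows from $M\le D$.

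**Prover.** Prover computes $\mathrm{Calls}(u^*)$, with values and children, in time $R\cdot\mathrm{poly}(D)$. In each invocation it needs the hint table and the caches $Z_t$. It computes the former by running Pivots on every row, and the latter by searching the stored call graph. This takes time $(k\lambda^i+\lambda^m)\,\mathrm{poly}(D)$.

By Lemmas 1, 4(c) and 5(c), its messages take time $\Lambda^m\,\mathrm{poly}(D)$ per invocation. Finally, $\Lambda^m=\phi^m\lambda^m\le\phi^m\lambda R$. ∎

## H Proof of Theorem 1

Let $\ell=\lceil\log T\rceil$ and $R=(\ell+1)T$. Since $T\ge8$, we have $\ell+1\le\log R=O(\log T)$. Set
$$L=\log(h/\delta)\ge1,\qquad a=\big\lceil\sqrt{L\log R}\,\big\rceil,\qquad b=\lceil\delta a\rceil,\qquad\lambda=2^a.$$
The parties construct the recursion of Lemma 2, which has fan-out $\phi=2^b$. They run CacheCertify for the value $\mathsf{done}(v)$ with the bound $R$. Completeness and soundness follow from Lemma 2 and Proposition 1.

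For the running times, we have $m=\lceil\log R/a\rceil\le\sqrt{\log R/L}+1$ and
$$\eta\le\frac{(h+1)(\ell+1)}{b}\le\frac{(h+1)\log R}{\delta a}\le\frac{(h+1)\,m}{\delta}.$$
Thus $1+\eta/m\le 2h/\delta=2^{L+1}$, and
$$M\le2\cdot4^m\big(e\,(1+\eta/m)\big)^m=2^{O(mL)}=2^{O(\sqrt{L\log T}+L)}.$$

Moreover, $2^L\le s\ell$ and $\Lambda\le2^{2a}$, and the recursion has size $\mathrm{poly}(s,\ell,2^a)$. Powers of $\ell$ are absorbed by $2^{O(\sqrt{\log T})}$. Hence
$$D\le s^{O(1)}\cdot2^{O(\sqrt{L\log T})},$$
and Proposition 2 gives part (c).

Finally,
$$\phi^m\le2^{(\delta a+1)m}\le R^{\delta}\,2^{a+m}.$$
By Proposition 2, Prover runs in time $R^{1+\delta}\,\mathrm{poly}(D)$, which is at most $T^{1+\delta}V$ for a suitable $V$ of the stated form. ∎

## I Proofs of Theorem 2 and Corollary 1

Let $x_0$ be the initial state and let $j^*=\lceil\log N\rceil$. We use the procedure Next of Example 1, with level $j$. It is correct on every graph, because $B_j(u)=\bigcup_{y\in B_{j-1}(u)}B_{j-1}(y)$.

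The main procedure has level $j^*+1$. It enumerates $B_{j^*}(x_0)$ using Next, and returns $\mathsf{overflow}$ if it finds more than $N$ states. Verifier never accepts that value.

Suppose it finds at most $N$ states. Then no state has distance exactly $2^{j^*}$ from $x_0$, since a shortest path to it would contain more than $N$ states of the ball. So $B_{j^*}(x_0)$ is the whole reachable set. As this set has at most $2^{j^*}$ elements, for every reachable $u$ the ball $B_{j^*}(u)$ consists of all states reachable from $u$.

The procedure counts the reachable states and records whether one of them is marked. For each marked reachable $u$, it also enumerates $B_{j^*}(u)$ and tests whether some element has $u$ as a successor. Every result other than $\mathsf{overflow}$ is therefore correct, regardless of whether $N$ was announced honestly.

If $N$ is a valid bound, there is no overflow. Every call $\mathrm{Next}(j,u,z)$ then has $u$ reachable, and $z$ reachable or equal to $-\infty$. There are $O(N^2\log N)$ such calls, and each executes $O(N)$ instructions of its own. The main procedure executes $O(N^2)$. So the program has size $\mathrm{poly}(s,\log N)$, depth $O(\log N)$, and cached time at most some $T=O(N^3\log N)$. Theorem 1 with $\delta=1/\lceil\log T\rceil$ gives Theorem 2.

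For Corollary 1, take the configuration graph of the machine and mark the accepting configurations. Prover announces the number $N$ of reachable configurations (or $4$, if that is larger), and Verifier rejects if it exceeds the assumed bound. Then $\log N\cdot\log\log N=O(\log^2n)$, so Verifier runs in polynomial time. ∎
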